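\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ind}{\mathrm{ind}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{facts}[lem]{Facts}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\newtheorem{rem}[lem]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}

\begin{document}

\title[Common fixed points for maps and nilpotent actions]{Existence of common fixed points for smooth maps and nilpotent Lie group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper is about the Lefschetz fixed point theorem in the presence of a non-compact group of symmetries. Let a connected nilpotent Lie group $G$ act smoothly on a closed manifold of any dimension, and let $f$ be a smooth map which commutes with the action, or normalizes it by a unipotent automorphism. We prove that, if the Lefschetz number of $f$ is not zero, then $f$ and $G$ have a common fixed point. We also prove a local version in terms of the fixed point index. We deduce that a connected Lie group is nilpotent if and only if all its smooth actions on compact manifolds with non-zero Euler characteristic have fixed points. For smooth actions, this extends Plante's theorem from surfaces to all dimensions and answers a question of Hirsch.
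\end{abstract}

\maketitle

\section{Introduction}

Index theory is the usual way of extracting fixed points from topology. The model is the Lefschetz theorem: one integer $L(f)$, computed from homology, can force a map $f$ of a closed manifold $M$ to have a fixed point. The situation is much less clear when one wants a point fixed by several transformations at once. If $f$ commutes with a smooth action of a compact torus, a classical argument applies: the fixed set of the torus is a submanifold, and the restriction of $f$ to it has the same Lefschetz number as $f$. For a non-compact group, even for $\RR$, this argument is not available. The fixed set of a smooth flow may be any closed set, and there is no index theory to be applied on it.

Here we consider a connected nilpotent Lie group $G$, acting smoothly on a manifold $M$. We say that a smooth map $f:M\to M$ is \emph{compatible} with the action if there is an automorphism $\theta$ of $G$, whose derivative $\theta_*$ is unipotent, such that
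$$f(gx)=\theta(g)f(x)\qquad\mbox{for all } g\in G,\ x\in M.$$
Maps which commute with the action are compatible with it, and so are the elements of $G$. The map $f$ need not be invertible, nor homotopic to the identity.

Most of the earlier work concerns surfaces. E.~Lima proved that every action of $\RR^k$ on a compact surface with non-zero Euler characteristic has a fixed point \cite{Lima}. J.~Plante extended this to connected nilpotent Lie groups \cite{Plante}, and both showed that it fails for the affine group of the line. M.~Hirsch obtained a local version of Plante's theorem \cite{Hirsch1}. There are analogues for discrete abelian and nilpotent groups of surface diffeomorphisms; see for instance \cite{Bonatti89,FHP,Ribon}.

In higher dimensions, and outside the algebraic and holomorphic settings, the published results that we know concern abelian groups. P.~Molino and F.-J.~Turiel bounded the dimension of the smallest orbit of an action of $\RR^k$ \cite{MT}. C.~Bonatti found common zeros for two commuting analytic vector fields in dimension at most four \cite{Bonatti92}, and Hirsch treated abelian Lie algebras of analytic vector fields in dimension three \cite{Hirsch2}. Results for non-analytic vector fields on $3$-manifolds were obtained, under additional hypotheses, by Bonatti and B.~Santiago \cite{BS} and by S.~Alvarez, Bonatti and Santiago \cite{ABS}. Hirsch asked in \cite{Hirsch1} whether a connected nilpotent Lie group can act without fixed points on a compact manifold of dimension greater than two with non-zero Euler characteristic.

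Our aim is to answer this question for smooth actions. We do so by proving a Lefschetz theorem. If $U$ is a relatively compact open set and $f$ has no fixed point on $\partial U$, we denote by $\ind(f,U)$ the fixed point index of $f$ in $U$ (see \cite[chapter VII]{Dold}).

\begin{thm}\label{thm1}
Let a connected nilpotent Lie group $G$ act smoothly on a manifold $M$ without boundary, and let $f:M\to M$ be a smooth map compatible with the action. Let $U\subset M$ be a relatively compact open set, such that $f$ has no fixed point on $\partial U$ and $\ind(f,U)\neq0$. Then $U$ contains a point fixed by $f$ and by $G$.

In particular, if $M$ is closed and $L(f)\neq 0$, then $f$ and $G$ have a common fixed point.
\end{thm}

The statement already has content for $G=\RR$: on a closed manifold, a smooth map which commutes with a smooth flow without rest points has zero Lefschetz number. On an odd-dimensional sphere, such a map therefore has degree one.

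\begin{rem}
Let $X$ be one of the vector fields of the action, and assume that it has no zero on $\partial U$ and a non-zero Poincar\'e--Hopf index in $U$. Up to sign, this index is the fixed point index of the time-$t$ map of $X$ for small $t>0$. So $G$ has a fixed point in $U$. This is the local statement conjectured in \cite{BS,ABS} for two commuting $C^1$ vector fields in dimension three. We get it for nilpotent groups in every dimension, but only for smooth actions.
\end{rem}

Taking $f=\mathrm{Id}$ in theorem~\ref{thm1} answers Hirsch's question. It turns out that the class of groups cannot be enlarged at all:

\begin{thm}\label{thm2}
For a connected Lie group $G$, the following are equivalent:
\begin{enumerate}
\item $G$ is nilpotent;
\item every smooth action of $G$ on a compact manifold with non-zero Euler characteristic, with or without boundary, has a fixed point.
\end{enumerate}
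\end{thm}

The scheme of the proof of theorem~\ref{thm1} has a loose parallel in the work of F.~B\'eguin and Z.~Rezig Boubaker on the torsion of surface diffeomorphisms \cite{BR}. They use a topological hypothesis to make an orbit follow a large prescribed path (a triangle, in their section~5). They then turn information on the two ends of an arc into information on the derivative at one point of the arc; the crux is to choose the arc so that it cannot spiral (their section~3). Our proof has two analogous steps, although there are no angles in higher dimensions and no statement of \cite{BR} is used. Our prescribed path is a polynomial path in the Lie algebra of $G$, travelled very slowly. Our arcs are semi-algebraic of bounded complexity, which is what prevents them from spiralling. We find an orbit which follows the path while remaining almost at rest, and which keeps this property under every infinitesimal change of the path. Nilpotency then shows that, away from the fixed points of $G$, this would require more than $\dim M$ degrees of freedom.

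The estimate on semi-algebraic arcs, and the reduction to it by Taylor polynomials, are a variant of Y.~Yomdin's quantitative Sard theorem \cite{Yomdin,YC}. The ordinary Sard theorem was applied to commuting vector fields in \cite{ABS}. Detecting slow motions by the smallness of their higher differences is a standard device in singular perturbation theory; see \cite{GKKZ}.

\subsection*{Comments and questions}
\begin{enumerate}
\item The hypothesis that $\theta_*$ is unipotent cannot be dropped. The map $x\mapsto 2x$ of $\RR/\ZZ$ has Lefschetz number $-1$ and normalizes the action of $\RR$ by rotations.

\item Let an arbitrary Lie group act smoothly on a compact manifold with non-zero Euler characteristic. By theorem~\ref{thm2}, every nilpotent subalgebra of its Lie algebra, for example a Cartan subalgebra or the nilradical, is contained in the isotropy algebra of some point.

\item Let $f$ be a compatible diffeomorphism of a closed manifold with $\chi(M)\neq0$. The numbers $L(f^k)$, $k\in\ZZ$, satisfy a linear recurrence which can be run backwards, and $L(f^0)=\chi(M)$. So $L(f^k)\neq0$ for some $k\geq1$, and $f$ has a periodic point fixed by $G$.

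\item The proof uses a large number of derivatives. It says nothing about continuous actions, which Hirsch's question also allows, nor about the $C^1$ form of the conjecture of \cite{BS,ABS}.

\item We need continuous parameters in $G$ in order to choose a generic path. \emph{Do two commuting smooth diffeomorphisms of a closed manifold with non-zero Euler characteristic have a common fixed point when they are $C^\infty$-close to the identity?} We do not know the answer in dimension greater than two.
\end{enumerate}

\subsection*{Organization of the paper}
Section~\ref{s.orbits} introduces the orbits driven by a path and their finite differences. In section~\ref{s.index}, we show that a non-zero index produces slow orbits. Theorem~\ref{thm1} is proved in section~\ref{s.thm1}, and theorem~\ref{thm2} in section~\ref{s.thm2}.

\subsection*{Conventions and notations}
Smooth means $C^\infty$. Until section~\ref{s.thm2}, $M$ is a manifold of dimension $n$ without boundary, properly embedded in some $\RR^q$. All vector spaces carry fixed euclidean norms. The Lie algebra of $G$ is $\g$, and for $Y\in\g$ and $x\in M$ we write $Y(x)=\frac{d}{dt}\big|_{t=0}\exp(tY)x\in T_xM\subset\RR^q$. The letter $\kappa$ denotes a small positive parameter. The constants $C$, and those implied by $O(\cdot)$, may change from line to line. They never depend on $\kappa$, nor on points and paths chosen in fixed compact sets.

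\section{Orbits driven by a slow path}
\label{s.orbits}

Let $G$ be a Lie group acting smoothly on $M$, and $f:M\to M$ a smooth map. Fix an integer $m\geq1$. We denote by $J$ the finite-dimensional vector space of polynomial paths $v:\RR\to\g$ of degree less than $m$. For $s\in\RR$, we write $v^s=v(\,\cdot+s)$. The maps $v\mapsto v^s$ form the flow of the linear vector field $v\mapsto v'$ on $J$. They are unipotent, so they preserve the Lebesgue measure.

For a sequence $y=(y_0,\dots,y_m)$ in a vector space, we set
$$\Delta y_j=y_{j+1}-y_j,\qquad \|\Delta^ky\|=\max_{0\leq j\leq m-k}|\Delta^ky_j|.$$

\begin{defi}
Let $x\in M$, $v\in J$ and $\kappa\in[0,1]$. The \emph{orbit of $x$ driven by $v$ at speed $\kappa$} is the sequence given by
$$x_0=x,\qquad x_{k+1}=f\big(\exp(v(k\kappa))\,x_k\big).$$
For $0\leq k\leq m$, we set $F_k(x,v)=\Delta^kx_0\in\RR^q$.
\end{defi}

The maps $F_k$ are smooth in $(x,v,\kappa)$, up to and including $\kappa=0$. We omit $\kappa$ from the notation, and $dF_k$ denotes the derivative with respect to $(x,v)$. Since $(x_1,x_2,\dots)$ is the orbit of $x_1$ driven by $v^\kappa$, we have
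\begin{equation}\label{e.shift}
F_{k+1}(x,v)=F_k(x_1,v^\kappa)-F_k(x,v).
\end{equation}
Informally, an orbit is \emph{slow} if $F_k(x,v)$ is not much larger than $\kappa^k$.

We need two elementary properties of finite differences. First, for any bilinear product, $\Delta^k(ab)_j=\sum_i\binom ki(\Delta^ia_j)(\Delta^{k-i}b_{j+i})$, so that
\begin{equation}\label{e.leibniz}
\|\Delta^k(ab)\|\leq C\sum_{i=0}^k\|\Delta^ia\|\,\|\Delta^{k-i}b\|.
\end{equation}
Second, slowness is preserved by smooth maps:

\begin{lem}\label{l.composition}
Let $\psi:\RR^q\to\RR^N$ be smooth and $0<\varepsilon\leq1$. Suppose that $|\Delta^ky_0|\leq A\varepsilon^k$ for $0\leq k\leq m$. Then $\|\Delta^k\psi(y)\|\leq C\varepsilon^k$ for $0\leq k\leq m$, where $C$ depends only on $\psi$, $A$ and $m$.
\end{lem}

\begin{proof}
The polynomial $P(t)=\sum_{k=0}^m\binom tk\Delta^ky_0$ satisfies $P(j)=y_j$ for $j=0,\dots,m$, and $P^{(k)}=O(\varepsilon^k)$ on $[0,m]$. By the chain rule, $(\psi\circ P)^{(k)}=O(\varepsilon^k)$ on $[0,m]$. A $k$-th difference of $\psi\circ P$ is an average of values of its $k$-th derivative.
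\end{proof}

Now we describe how an orbit depends on the path when $f$ normalizes the action. For $w\in J$, we denote by $\partial_w$ the derivative with respect to $v$ in the direction $w$, the initial point $x$ being fixed.

\begin{lem}\label{l.variation}
Assume that $f(gx)=\theta(g)f(x)$ for an automorphism $\theta$ of $G$. For $X\in\g$, set
$$A(X)=\theta_*\circ\Ad(\exp X),\qquad B(X)=\theta_*\circ\int_0^1\Ad(\exp tX)\,dt.$$
Then $\partial_wx_k=Z_k(x_k)$, where the elements $Z_k\in\g$ are defined by
\begin{equation}\label{e.recurrence}
Z_0=0,\qquad Z_{k+1}=A(v(k\kappa))\,Z_k+B(v(k\kappa))\,w(k\kappa).
\end{equation}
\end{lem}

\begin{proof}
We argue by induction on $k$. Let $X=v(k\kappa)$ and $Y=w(k\kappa)$. By the formula for the derivative of the exponential map, the curve $\tau\mapsto\exp(X+\tau Y)\exp(\tau Z_k)\exp(-X)$ leaves the identity with velocity
$$\Ad(\exp X)Z_k+\int_0^1\Ad(\exp tX)Y\,dt.$$
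So $\partial_w(\exp(X)x_k)$ is the value of this element of $\g$ at the point $\exp(X)x_k$. It remains to use that $d_yf(Z(y))=(\theta_*Z)(f(y))$ for all $Z\in\g$ and $y\in M$.
\end{proof}

\section{Index and slow orbits}
\label{s.index}

In this section, $G$ is any Lie group acting smoothly on $M$, and $f$ is any smooth map. We fix $m\geq1$ and $\eta\in(0,1)$, and we write
$$\Lambda=\kappa^{-\eta}.$$
Note that $\kappa\Lambda\to0$ as $\kappa\to0$. Our goal is the following proposition.

\begin{pro}\label{p.slow}
Assume that $\ind(f,U)\neq0$, and let $Q$ be a sufficiently small closed ball centred at $0$ in $J$. There is a constant $C$ such that, for every small enough $\kappa>0$, one can find $x\in U$ and $v\in Q$ with the following properties:
\begin{enumerate}
\item $|F_k(x,v)|\leq C(\kappa\Lambda)^k$ for $0\leq k\leq m$;
\item for every $w\in J$, there exists $\xi\in T_xM$ such that
$$|dF_k(x,v)(\xi,w)|\leq C\Lambda(\kappa\Lambda)^k|w|\qquad\mbox{for }0\leq k\leq m.$$
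\end{enumerate}
\end{pro}

The proposition is easy to believe. Each map $f\circ\exp(v(s))$ has a fixed point in $U$. If this fixed point is non-degenerate, it depends smoothly on $v(s)$, and there is a slow orbit beside it. The difficulty is that the fixed points may be arbitrarily degenerate, and that we may not perturb $f$. So we need a substitute for the implicit function theorem. It will say that, for most $v$, a motion of $v$ can be compensated by a motion of $x$ in such a way that the functions $F_k$ keep their order of magnitude.

Denote by $H_1,\dots,H_N$ all the scalar components of $F_0,\dots,F_m$. Fix a compact set $K\subset M$ containing $\overline U$ in its interior.

\begin{defi}
Let $W$ be a vector field on $J$. A path $v\in J$ is \emph{good for $W$} if, for every $x\in K$, there exists $\xi\in T_xM$ such that
\begin{equation}\label{e.good}
|\xi|<\Lambda\quad\mbox{and}\quad |dH_i(x,v)(\xi,W(v))|<\Lambda\big(|H_i(x,v)|+\kappa^m\big)\quad\mbox{for all } i.
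\end{equation}
\end{defi}

The inequalities are strict and $K$ is compact, so the good paths form an open set.

\begin{lem}\label{l.good}
Let $W$ be a constant vector field on $J$, or the vector field $v\mapsto v'$, and let $(\varphi^s)$ be its flow. Let $\mathcal B$ be the closed set of those $v\in J$ such that $\varphi^s(v)$ is not good for $W$ for some $s\in[0,\kappa]$. For every compact $Q\subset J$, the Lebesgue measure of $\mathcal B\cap Q$ tends to $0$ with $\kappa$.
\end{lem}

We first explain how the proposition follows from this lemma.

\begin{proof}[Proof of proposition~\ref{p.slow}, assuming lemma~\ref{l.good}]
Fix a basis of $J$. For small $\kappa$, lemma~\ref{l.good} provides $v\in Q$ which is good for each vector of this basis, and such that $v^s$ is good for the vector field $u\mapsto u'$ for all $s\in[0,\kappa]$.

The conditions \eqref{e.good} are open, and convex in $\xi$. A partition of unity therefore gives a smooth compactly supported time-dependent vector field $(\xi_s)_{s\in[0,\kappa]}$ on $M$, with $|\xi_s|<\Lambda$ everywhere, such that $\xi_s(y)$ satisfies \eqref{e.good} at $(y,v^s)$ for the field $u\mapsto u'$, for every $y\in K$. Let $(h_s)$ be the isotopy that it generates, with $h_0=\mathrm{Id}$. The maps $h_s$ and $h_s^{-1}$ move points by at most $\kappa\Lambda$. In particular, $h_s(\overline U)\subset K$ if $\kappa$ is small. For $y\in\overline U$, the function $\rho(s)=H_i(h_s(y),v^s)$ satisfies $|\rho'|\leq\Lambda(|\rho|+\kappa^m)$. Since $e^{\kappa\Lambda}-1\leq2\kappa\Lambda$, Gronwall's lemma yields
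\begin{equation}\label{e.gronwall}
|H_i(h_\kappa(y),v^\kappa)-H_i(y,v)|\leq2\kappa\Lambda\big(|H_i(y,v)|+\kappa^m\big).
\end{equation}

If $Q$ and $\kappa$ are small, the map $y\mapsto h_\kappa^{-1}\big(f(\exp(v(0))y)\big)$ is uniformly close to $f$ on $\overline U$. So it has the same index in $U$, and it has a fixed point $x\in U$. For the orbit of $x$ driven by $v$, this means that $x_1=h_\kappa(x)$. Formulas \eqref{e.shift} and \eqref{e.gronwall} give
$$|F_{k+1}(x,v)|\leq C\kappa\Lambda\big(|F_k(x,v)|+\kappa^m\big)\qquad\mbox{for }0\leq k<m.$$
As $F_0(x,v)=x$ is bounded and $\kappa^m\leq(\kappa\Lambda)^k$ for $k\leq m$, item~(1) follows by induction. When $w$ belongs to the chosen basis, item~(2) follows from \eqref{e.good} and item~(1). The general case is obtained by taking linear combinations.
\end{proof}

It remains to prove lemma~\ref{l.good}. We begin with polynomials, for which we use the following classical properties of semi-algebraic sets.

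\begin{facts}[see {\cite[chapters 2, 3, 6 and 7]{vdD}}]\label{f.semialgebraic}~
\begin{enumerate}
\item A set defined from polynomial inequalities by boolean operations and quantifiers over real variables is semi-algebraic.
\item If $S\subset\RR^a\times\RR^b$ is semi-algebraic, there is a semi-algebraic map, defined on the projection of $S$ to $\RR^a$, whose graph is contained in $S$.
\item Let $E\subset\RR^a\times\RR$ and $\gamma:E\to\RR^b$ be semi-algebraic. There is an integer $C$ such that, for every $p\in\RR^a$, the fibre $E_p\subset\RR$ is a disjoint union of at most $C$ points and open intervals, and on each of these intervals all the components of $\gamma(p,\cdot)$ are $C^1$ and monotone (possibly constant).
\end{enumerate}
\end{facts}

\begin{lem}\label{l.polynomial}
Let $D\times I\subset\RR^n\times\RR$ be a closed cube of side at most $1$. Let $P_1,\dots,P_N$ be polynomials of degree at most $d$, bounded in absolute value by $A$ on $D\times I$, and let $\delta,\lambda>0$. Let $E$ be the set of those $s\in I$ for which there is a point $x\in D$ at which no $\xi\in\RR^n$ satisfies
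\begin{equation}\label{e.polynomial}
|\xi|\leq\lambda\quad\mbox{and}\quad|dP_i(x,s)(\xi,1)|\leq\lambda\big(|P_i(x,s)|+\delta\big)\quad\mbox{for all } i.
\end{equation}
Then $E$ is a union of at most $C$ points and intervals, of total length at most
$$\frac C\lambda\big(1+\log(1+A/\delta)\big),$$
where $C$ depends only on $n$, $N$ and $d$.
\end{lem}

\begin{proof}
Regard the cube, the coefficients of the $P_i$, and the numbers $\delta$ and $\lambda$ as parameters. By items (1) and (2) of facts~\ref{f.semialgebraic}, we can choose for each $s\in E$ a point $x(s)\in D$ at which \eqref{e.polynomial} has no solution, semi-algebraically in $s$ and in the parameters. Set $p_i(s)=P_i(x(s),s)$. By item~(3), $E$ is a union of at most $C(n,N,d)$ points and open intervals, and on each interval the coordinates of $x(s)$ and the functions $p_i$ are $C^1$ and monotone.

On such an interval, the tangent vector $\xi=x'(s)$ does not satisfy \eqref{e.polynomial}. Hence
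$$\lambda\leq|x'(s)|+\sum_{i=1}^N\frac{|p_i'(s)|}{|p_i(s)|+\delta}.$$
By monotonicity, the integral of the right-hand side is controlled by the values at the two ends of the interval: it is at most $n+2N\log(1+A/\delta)$. This bounds the length of the interval.
\end{proof}

\begin{proof}[Proof of lemma~\ref{l.good}]
Let $Q'$ be a compact set containing $\varphi^{-s}(Q)$ for all $s\in[0,1]$.

\begin{claim}\label{c.line}
For small $\kappa$ and every $u\in Q'$, the set of those $s\in[0,2]$ such that $\varphi^s(u)$ is not good for $W$ is contained in a union of at most $C\kappa^{-\eta/2}$ intervals, of total length at most $C\kappa^{\eta/4}\log(1/\kappa)$.
\end{claim}

\begin{proof}
Cover $K$ by finitely many sets, each of which is the cube $[0,1]^n$ in a chart defined on a larger open set. It is enough to work in one of these charts. The functions $\widetilde H_i(x,s)=H_i(x,\varphi^s(u))$ on $[0,1]^n\times[0,2]$ have derivatives of each order bounded independently of $u$ and $\kappa$.

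Cut $[0,1]^n\times[0,2]$ into cubes of side $1/\lceil\kappa^{-\eta/(2n+2)}\rceil$. There are at most $C\kappa^{-\eta/2}$ of them. Fix an integer $d$ with $d\eta/(2n+2)\geq m+1$. On each small cube, let $P_i$ be the Taylor polynomial of degree $d$ of $\widetilde H_i$ at the centre. On this cube,
$$|\widetilde H_i-P_i|+|d\widetilde H_i-dP_i|\leq C\kappa^{m+1}.$$
Apply lemma~\ref{l.polynomial} to each small cube, with $\delta=\kappa^m$ and $\lambda=\kappa^{-3\eta/4}$. The union of all the exceptional sets consists of at most $C\kappa^{-\eta/2}$ points and intervals, of total length at most $C\kappa^{-\eta/2}\kappa^{3\eta/4}\log(1/\kappa)$.

Let $s$ be outside this union and $x\in[0,1]^n$. Take a small cube containing $(x,s)$ and a solution $\xi$ of \eqref{e.polynomial}. The norm of $\xi$ as a vector of $\RR^q$ is at most $C\lambda$, and at the point $(x,s)$,
$$|d\widetilde H_i(\xi,1)|\leq\lambda\big(|\widetilde H_i|+C\kappa^{m+1}+\kappa^m\big)+C\kappa^{m+1}(\lambda+1)\leq C\lambda\big(|\widetilde H_i|+\kappa^m\big).$$
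Since $C\lambda<\Lambda$ for small $\kappa$, the path $\varphi^s(u)$ is good for $W$.
\end{proof}

Enlarge each interval of claim~\ref{c.line} by $\kappa$. We find that, for every $u\in Q'$, the set $\{s\in[0,1]\mid\varphi^s(u)\in\mathcal B\}$ has measure at most
$$\beta(\kappa)=C\kappa^{\eta/4}\log(1/\kappa)+C\kappa^{1-\eta/2}.$$
The flow $(\varphi^s)$ preserves the Lebesgue measure. So Fubini's theorem gives
$$\mathrm{Leb}(\mathcal B\cap Q)\leq\int_0^1\mathrm{Leb}\{u\in Q'\mid\varphi^s(u)\in\mathcal B\}\,ds\leq\beta(\kappa)\,\mathrm{Leb}(Q'),$$
which tends to $0$ with $\kappa$.
\end{proof}

\section{Proof of theorem \ref{thm1}}
\label{s.thm1}

We place ourselves under the hypotheses of theorem~\ref{thm1}, and assume that no point of $U$ is fixed by both $f$ and $G$. The fixed points of $f$ in $U$ form a non-empty compact set, disjoint from the fixed set of $G$. Shrinking $U$ around this compact set does not change the index. So we may assume that $G$ has no fixed point in $\overline U$. Since $G$ is connected and $\theta_*$ is invertible, compactness gives a constant $c>0$ such that
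\begin{equation}\label{e.c}
\mbox{for every $x\in\overline U$, there is a unit vector $Y\in\g$ with }|(\theta_*Y)(x)|\geq2c.
\end{equation}

The lower central series of $\g$ is invariant under $\theta_*$, and $G$ acts trivially on its successive quotients. As $\theta_*$ is unipotent, this series can be refined into a flag of subspaces $\g=\g_0\supset\g_1\supset\dots\supset\g_r=0$, with $r\geq1$, such that
\begin{equation}\label{e.flag}
(A(X)-\mathrm{Id})\,\g_l\subset\g_{l+1}\qquad\mbox{for all }X\in\g\mbox{ and }0\leq l<r,
\end{equation}
where $A(X)$ is the operator of lemma~\ref{l.variation}. We choose
$$m=rn+1\qquad\mbox{and}\qquad\eta=\frac1{2m(m+1)}.$$
Let $Q$ be a small ball in $J$, independent of $\kappa$. For small $\kappa$, let $x\in U$ and $v\in Q$ be given by proposition~\ref{p.slow}, and let $(x_0,\dots,x_m)$ be the orbit of $x$ driven by $v$. By item~(1) of the proposition, $x_k=x+O(\kappa\Lambda)$ for $k\leq m$.

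Choose $Y$ as in \eqref{e.c}, and a linear form $p$ of norm $1$ on $\RR^q$ with $p((\theta_*Y)(x))\geq2c$. Recall that $B(0)=\theta_*$. So, if $Q$ and $\kappa$ are small enough,
\begin{equation}\label{e.diagonal}
p\Big(\big(B(v(j\kappa))Y\big)(x_{j+1})\Big)\geq c\qquad\mbox{for }0\leq j<m.
\end{equation}
Consider the paths
$$w_j(s)=s(s-\kappa)\cdots(s-(j-1)\kappa)\,Y,\qquad0\leq j<m,$$
where $w_0$ is the constant path $Y$. They belong to $J$ and are bounded independently of $\kappa$. We define an $m\times m$ matrix $T$ by
$$T_{kj}=\kappa^{-(k+1)}\,p\big(\partial_{w_j}F_{k+1}(x,v)\big),\qquad0\leq j,k<m.$$
It measures the response of the orbit to a change of the path. The contradiction will come from three estimates on $T$. The first one uses the absence of fixed points, the second one uses nilpotency, and the third one uses the dimension of $M$.

\setcounter{claim}{0}
\begin{claim}\label{c.det}
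One has $|\det T|\geq c^m\kappa^{-m}$.
\end{claim}

\begin{proof}
Apply lemma~\ref{l.variation} with $w=w_j$. We have $w_j(k\kappa)=0$ for $k<j$, and $w_j(j\kappa)=j!\,\kappa^jY$. So \eqref{e.recurrence} gives
$$Z_0=\dots=Z_j=0,\qquad Z_{j+1}=j!\,\kappa^jB(v(j\kappa))Y.$$
Now $F_{k+1}$ is a linear combination of $x_0,\dots,x_{k+1}$ in which $x_{k+1}$ has coefficient $1$. Hence $T_{kj}=0$ for $k<j$, and $T_{jj}=\kappa^{-(j+1)}p(Z_{j+1}(x_{j+1}))$. By \eqref{e.diagonal}, the matrix $T$ is triangular with diagonal entries at least $c/\kappa$.
\end{proof}

\begin{claim}\label{c.norm}
One has $\|T\|\leq C\kappa^{-r}\Lambda^m$.
\end{claim}

\begin{proof}
Let $w$ be one of the paths $w_j$. We rewrite \eqref{e.recurrence} as
$$\Delta Z_k=a_kZ_k+b_k,\qquad a_k=A(v(k\kappa))-\mathrm{Id},\qquad b_k=B(v(k\kappa))w(k\kappa).$$
The sequences $a$ and $b$ are obtained by sampling, with step $\kappa$, smooth functions with bounded derivatives. So $\|\Delta^ia\|$ and $\|\Delta^ib\|$ are $O(\kappa^i)$.

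Let $Z^{(l)}$ be the image of the sequence $Z$ in $\g/\g_l$. We show by induction on $l$ that
\begin{equation}\label{e.induction}
\|\Delta^iZ^{(l)}\|=O(\kappa^{i-l})\qquad\mbox{for }0\leq i\leq m.
\end{equation}
This is trivial for $l=0$. It also holds for $i=0$ and every $l$, because $Z_0,\dots,Z_m$ are bounded. By \eqref{e.flag}, $a_k$ induces a linear map from $\g/\g_l$ to $\g/\g_{l+1}$, and
$$\Delta Z^{(l+1)}_k=a_kZ^{(l)}_k+b_k\quad\mbox{in }\g/\g_{l+1}.$$
If \eqref{e.induction} holds for $l$, then \eqref{e.leibniz} gives $\|\Delta^{i+1}Z^{(l+1)}\|=O(\kappa^{i-l})$ for $0\leq i<m$. This is \eqref{e.induction} for $l+1$. For $l=r$, we obtain $\|\Delta^iZ\|=O(\kappa^{i-r})$.

For $y\in M$, let $e(y):\g\to\RR^q$ be the linear map $X\mapsto X(y)$. The map $e$ extends smoothly to $\RR^q$. By item~(1) of proposition~\ref{p.slow} and lemma~\ref{l.composition}, the $i$-th differences of the sequence $(e(x_k))_k$ are $O((\kappa\Lambda)^i)$. According to lemma~\ref{l.variation}, $\partial_wF_k(x,v)$ is the $k$-th difference at $0$ of the sequence $(e(x_i)Z_i)_i$. Using \eqref{e.leibniz} once more, we get
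$$|\partial_wF_k(x,v)|\leq C\sum_{i=0}^k(\kappa\Lambda)^i\kappa^{k-i-r}\leq C\kappa^{k-r}\Lambda^m$$
for $1\leq k\leq m$. The claim follows.
\end{proof}

\begin{claim}\label{c.rank}
There is a matrix $R$ of rank at most $n$ such that $\|T+R\|\leq C\Lambda^{m+1}$.
\end{claim}

\begin{proof}
Let $\xi_j\in T_xM$ be the vector associated with $w_j$ by item~(2) of proposition~\ref{p.slow}, and set
$$R_{kj}=\kappa^{-(k+1)}\,p\big(dF_{k+1}(x,v)(\xi_j,0)\big).$$
The linear map $R$ factors through $T_xM$, so its rank is at most $n$. Moreover,
$$|T_{kj}+R_{kj}|\leq\kappa^{-(k+1)}\,|dF_{k+1}(x,v)(\xi_j,w_j)|\leq C\Lambda^{k+2}\leq C\Lambda^{m+1},$$
as required.
\end{proof}

\begin{proof}[End of the proof of theorem~\ref{thm1}]
Choose an orthonormal basis of $\RR^m$ in which $m-n$ vectors belong to the kernel of $R$. On these vectors, $T$ coincides with $T+R$. Hadamard's inequality and claims~\ref{c.norm} and~\ref{c.rank} give
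$$|\det T|\leq\|T\|^n\,\|T+R\|^{m-n}\leq C\kappa^{-rn}\Lambda^{m(m+1)}=C\kappa^{-m+1/2}.$$
For small $\kappa$, this contradicts claim~\ref{c.det}.
\end{proof}

\begin{rem}
What matters in claim~\ref{c.norm} is that the exponent $r$ does not depend on $m$. Without \eqref{e.flag}, one only has $\|T\|=O(\kappa^{-m})$, and a single direction of $T_xM$ can account for the whole determinant. The argument treats all of $\g$ at once. It never restricts the action to the fixed set of the centre, which may be a wild set.
\end{rem}

\section{Proof of theorem \ref{thm2}}
\label{s.thm2}

\begin{proof}[Proof that (1) implies (2)]
Let the connected nilpotent group $G$ act on a compact manifold $M$ with $\chi(M)\neq0$. If $M$ is closed, we apply theorem~\ref{thm1} to $f=\mathrm{Id}$, whose Lefschetz number is $\chi(M)$. If $\chi(\partial M)\neq0$, we apply the same argument to $\partial M$.

In the remaining case, the double of $M$ has Euler characteristic $2\chi(M)\neq0$. In collar coordinates $(y,t)\in\partial M\times[0,1)$, each vector field of the action has the form $\alpha(y,t)+t\beta(y,t)\partial_t$, where $\alpha$ is tangent to the factor $\partial M$, and $\alpha$ and $\beta$ are smooth. Give the double the smooth structure in which $(y,u)$ are coordinates near $\partial M$, where $t=e^{-1/u^2}$ and the sign of $u$ distinguishes the two copies of $M$. The doubled vector field reads
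$$\alpha\big(y,e^{-1/u^2}\big)+\frac{u^3}2\,\beta\big(y,e^{-1/u^2}\big)\,\partial_u,$$
which is smooth. The bracket relations persist by continuity. So the universal cover of $G$ acts smoothly on the double. It has a fixed point there, which gives a fixed point of $G$ in $M$.
\end{proof}

For the converse, we use two lemmas. The first one is a smooth form of the example of Lima and Plante \cite{Lima,Plante}. The second one is standard Lie theory. We include the proofs, which are short.

\begin{lem}\label{l.affine}
The group $\mathrm{Aff}_+(\RR)$ of orientation-preserving affine maps of the line acts smoothly on the $2$-sphere without fixed points.
\end{lem}

\begin{proof}
The group acts on $\CC$ by $z\mapsto az+b$, with $a>0$ and $b\in\RR$. This action is generated by the radial vector field $E$ and a non-zero constant vector field $S$. For $|z|>1$, use the coordinates
$$\rho=(\log|z|)^{-1/2},\qquad\phi=\arg z-\log|z|\in\RR/2\pi\ZZ.$$
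Then $E=-\frac12\rho^3\partial_\rho-\partial_\phi$. The coefficients of $S$ are products of $e^{-1/\rho^2}$ by polynomials in $\rho$, $\cos(\phi+\rho^{-2})$ and $\sin(\phi+\rho^{-2})$, so they are flat at $\rho=0$. Add the circle $\rho=0$, and glue a second copy of the resulting disc using the reflection $\rho\mapsto-\rho$. Both vector fields extend smoothly to this sphere, with the same bracket relation. The field $S$ vanishes only on the circle $\rho=0$, where $E$ does not. Since $\mathrm{Aff}_+(\RR)$ is simply connected, these fields generate the required action.
\end{proof}

\begin{lem}\label{l.quotient}
A connected solvable Lie group $G$ which is not nilpotent has a smooth affine action on a real affine space of dimension $1$ or $2$, which contains all the translations, and whose linear part is irreducible and non-trivial.
\end{lem}

\begin{proof}
The lower central series of $\g$ stabilizes at an ideal $\mathfrak n\neq0$, with $[\g,\mathfrak n]=\mathfrak n$. Let $\mathfrak m$ be maximal among the ideals of $\g$ strictly contained in $\mathfrak n$. The representation of $\g$ on $V=\mathfrak n/\mathfrak m$ is irreducible and non-trivial. By Lie's theorem, $V$ can be identified with $\RR$ or $\CC$ so that each $X\in\g$ acts by multiplication by a scalar $\mu(X)$. The linear map $\mu$ is not zero, and vanishes on $[\g,\g]\supset\mathfrak n$. In particular, $V$ is an abelian ideal of $\g/\mathfrak m$.

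Fix $X_0\in\g/\mathfrak m$ with $\mu(X_0)\neq0$. The operator $\ad X_0$ is invertible on $V$ and nilpotent on $\g/\mathfrak n$. Hence $\g/\mathfrak m=V\oplus\mathfrak h$, where $\mathfrak h$, the generalized kernel of $\ad X_0$, is a subalgebra. The subspace $\mathfrak k=\mathfrak h\cap\ker\mu$ contains $[\mathfrak h,\mathfrak h]$ and commutes with $V$, so it is an ideal. The quotient $\mathfrak q=(\g/\mathfrak m)/\mathfrak k$ contains $V$, and $\mathfrak q/V$ is abelian.

The adjoint action of $G$ on $\mathfrak q$ is therefore trivial modulo $V$, and preserves the affine subspace $X_0+V$. Its linear part is the representation of $G$ on $V$. If $Y\in\mathfrak n$ has image $y\in V$, then $\exp Y$ acts on $X_0+V$ as the translation by $-\mu(X_0)y$. Every translation is obtained in this way.
\end{proof}

\begin{proof}[Proof that (2) implies (1)]
Assume that $G$ is not nilpotent. If it is not solvable, let it act through the adjoint representation on the manifold of complete flags of $\g\otimes\CC$. This closed manifold has Euler characteristic $(\dim\g)!$. There is no fixed point, since a fixed flag would make $\ad(\g)$ triangular, and hence $\g$ solvable.

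If $G$ is solvable, consider the affine action given by lemma~\ref{l.quotient}. If the affine space is a line, then $G$ maps onto $\mathrm{Aff}_+(\RR)$, and lemma~\ref{l.affine} gives an action on the $2$-sphere without fixed points. If it is a plane, we extend the action to the projective plane, whose Euler characteristic is $1$. There is no fixed point in the affine part, because of the translations. There is none on the line at infinity, because the linear part is irreducible. In every case, (2) fails.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABS} S.~Alvarez, C.~Bonatti and B.~Santiago. Existence of common zeros for commuting vector fields on 3-manifolds II. Solving global difficulties. \emph{Proc. London Math. Soc.} 121 (2020). arXiv:1710.06743.

\bibitem{BR} F.~B\'eguin and Z.~Rezig Boubaker. Existence of orbits with non-zero torsion for certain types of surface diffeomorphisms. \emph{J. Math. Soc. Japan} 65 (2013).

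\bibitem{Bonatti89} C.~Bonatti. Un point fixe commun pour des diff\'eomorphismes commutants de $S^2$. \emph{Ann. of Math.} 129 (1989).

\bibitem{Bonatti92} C.~Bonatti. Champs de vecteurs analytiques commutants, en dimension 3 ou 4: existence de z\'eros communs. \emph{Bol. Soc. Brasil. Mat.} 22 (1992).

\bibitem{BS} C.~Bonatti and B.~Santiago. Existence of common zeros for commuting vector fields on three manifolds. \emph{Ann. Inst. Fourier} 67 (2017). arXiv:1504.06104.

\bibitem{Dold} A.~Dold. \emph{Lectures on algebraic topology}. Springer, 1972.

\bibitem{vdD} L.~van den Dries. \emph{Tame topology and o-minimal structures}. London Math. Soc. Lecture Note Series 248, Cambridge University Press, 1998.

\bibitem{FHP} J.~Franks, M.~Handel and K.~Parwani. Fixed points of abelian actions on $S^2$. \emph{Ergodic Theory Dynam. Systems} 27 (2007).

\bibitem{GKKZ} C.~W.~Gear, T.~J.~Kaper, I.~G.~Kevrekidis and A.~Zagaris. Projecting to a slow manifold: singularly perturbed systems and legacy codes. \emph{SIAM J. Appl. Dyn. Syst.} 4 (2005).

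\bibitem{Hirsch1} M.~W.~Hirsch. Fixed points of local actions of nilpotent Lie groups on surfaces. arXiv:1405.2331.

\bibitem{Hirsch2} M.~W.~Hirsch. Zero sets of abelian Lie algebras of vector fields. \emph{J. Lie Theory} 27 (2017), 907--914.

\bibitem{Lima} E.~L.~Lima. Common singularities of commuting vector fields on 2-manifolds. \emph{Comment. Math. Helv.} 39 (1964).

\bibitem{MT} P.~Molino and F.-J.~Turiel. Une observation sur les actions de $\RR^p$ sur les vari\'et\'es compactes de caract\'eristique non nulle. \emph{Comment. Math. Helv.} 61 (1986).

\bibitem{Plante} J.~F.~Plante. Fixed points of Lie group actions on surfaces. \emph{Ergodic Theory Dynam. Systems} 6 (1986).

\bibitem{Ribon} J.~Rib\'on. Fixed points of nilpotent actions on surfaces of negative Euler characteristic. arXiv:2101.04871.

\bibitem{Yomdin} Y.~Yomdin. The geometry of critical and near-critical values of differentiable mappings. \emph{Math. Ann.} 264 (1983).

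\bibitem{YC} Y.~Yomdin and G.~Comte. \emph{Tame geometry with application in smooth analysis}. Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
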